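# Jordan identities in finitely many variables are finitely based

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in characteristic ≠ 2, the free Jordan algebra of any finite rank D is a subdirect product of the free special Jordan algebra and a PI-algebra. In characteristic 0 it follows that every system of Jordan identities in D variables is equivalent to a finite subsystem. In particular, the special identities in D variables have a finite basis. This was known for D ≤ 3. The proof uses the cyclic symmetry of special identities found by Kashuba and Mathieu.

## 1. Introduction

Let F be a field of characteristic ≠ 2. Let J = J(D) be the free Jordan algebra on x₁,…,x_D, and let A = F⟨x₁,…,x_D⟩. There is a canonical homomorphism π: J → A⁽⁺⁾, where A⁽⁺⁾ has the product a·b = (ab+ba)/2. Its kernel S = S(D) is the ideal of *special identities*, or *s-identities*, in D variables.

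A *T-ideal* is an ideal stable under all endomorphisms. A Jordan algebra is *PI* if it satisfies an identity that is not an s-identity.

The local Specht problem for Jordan algebras asks whether, in characteristic 0, every T-ideal of J(D) is finitely generated as a T-ideal. It includes the question whether the s-identities in D variables have a finite basis.

### Previous results

- Shirshov proved that S(2) = 0 (see [J]), and Glennie [G] proved that S(3) ≠ 0.
- Vaĭs and Zelmanov [VZ] proved the Specht property for finitely generated Jordan **PI**-algebras in characteristic 0. This handles the T-ideals not contained in S.
- Sverchkov [Sv] proved that all s-identities in **three** variables follow from Glennie's identity. To my knowledge, no finite basis theorem was known for S(D) with D ≥ 4, or for arbitrary T-ideals inside S(3).
- Zelmanov's structure theory [Z1, Z2] separates special from exceptional algebras modulo radicals; see also the recent paper [SZ]. This does not give a decomposition of J(D) itself, which has nonzero nilpotent elements for D ≥ 32 [M1].

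### New results

**Theorem A.** *For every finite D, the algebra J(D) has a nonzero T-ideal N with N ∩ S(D) = 0. Thus J(D) is a subdirect product of the free special Jordan algebra J(D)/S(D) and the PI-algebra J(D)/N.*

**Theorem B.** *Let char F = 0. For every finite D, the T-ideals of J(D) satisfy the ascending chain condition. Hence every set of Jordan identities in D variables is equivalent to a finite subset. In particular, the s-identities in D variables follow from finitely many of them.*

Theorem A also implies that S(D) has polynomial growth (Section 7). Its main ingredient holds in all Jordan algebras, without finite generation. Write p(B) for the ideal of B generated by the values of a polynomial p.

**Theorem C.** *For every n there is a multilinear Jordan polynomial p, not an s-identity, with the following property. Let f(x₀,x₁,…,x_k) be an s-identity of degree ≤ n that is linear in x₀. Then, in every Jordan algebra B,*

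$$f(q,b_1,\dots,b_k)=0\qquad\text{for all } q\in p(B),\ b_i\in B.$$

The finite basis in Theorem B depends on D. We do not settle whether one finite set of s-identities suffices for all D.

### Method

Kashuba and Mathieu [KM] studied the characters of free Jordan algebras. Their conjectural formula was disproved in [DH], but they also proved a cyclicity theorem: the multilinear s-identities of degree n carry an action of the symmetric group on n+1 letters. So the output of an s-identity can be exchanged with an input.

In Section 3 we construct an operator that kills the *output* of every s-identity of bounded degree. In Section 4 cyclicity moves this operator to an *input*, which gives Theorem C. As a result, associative calculations of bounded degree become valid in J as soon as one argument lies in p(J).

We then construct a section of π over an ideal. This uses two further tools from [KM, §5]: the space Λ²J/⟨a∧a²⟩, and the freeness of one-sided ideals of A.

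## 2. Notation and quoted results

Jordan algebras need not be unital, and their product is written a·b. Put

$$L_ab=a\cdot b,\qquad V_a=2L_a,\qquad U_a=2L_a^2-L_{a^2}.$$

Let 𝒥 be the free Jordan algebra on countably many variables, and 𝒜 the free unital associative algebra on the same variables. The canonical map π: 𝒥 → 𝒜⁽⁺⁾ preserves multidegrees. Its kernel consists of the s-identities, and we put SJ = π(𝒥). Let * be the reversal involution of 𝒜, and put {w} = (w+w*)/2. Elements fixed by * are called *symmetric*.

We use the following standard facts [J, ZSSS]. Unital hulls and scalar extensions of Jordan algebras are Jordan. The operators [L_a,L_b] are derivations, and U_{U_a b} = U_aU_bU_a. Moreover,

$$[L_a,L_{a^2}]=0,\tag{1}$$

$$L_aL_bL_c+L_cL_bL_a+L_{(a\cdot c)\cdot b}=L_{a\cdot b}L_c+L_{b\cdot c}L_a+L_{c\cdot a}L_b.\tag{2}$$

If a linear map B → End(M) satisfies (1) and (2), then the split null extension B ⊕ M is Jordan.

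The proofs of Theorems A and C use three further classical theorems.

**(F1)** (Cohn [C1], Macdonald [Mac].) Every symmetric element of F⟨X,Y⟩ is a Jordan polynomial in X, Y and 1. Every symmetric element of F⟨X,Y,Z⟩ that is linear in Z is the image of a *unique* Jordan polynomial in X, Y, Z that is linear in Z.

**(F2)** (Zelmanov's tetrad eaters [Z2]; see also [MZ].) There is a nonzero T-ideal ℋ of SJ such that {habc} ∈ SJ for all h ∈ ℋ and a,b,c ∈ SJ.

**(F3)** (Cohn [C2].) Every right ideal of a free associative algebra is a free module.

## 3. An operator that kills s-identities

Let C = F⟨X,Y⟩. Let τ be the flip of C⊗C, let Λ be its fixed subalgebra, and put tr(c) = c+τ(c). Note that tr(c)θ = tr(cθ) for θ ∈ Λ.

Fix elements x, y of a Jordan algebra B. For θ = Σ uᵢ⊗vᵢ ∈ Λ, the element Σ uᵢZvᵢ* is symmetric. Evaluating its unique Jordan lift (F1) at (x,y,b) defines an element ρ(θ)b. By uniqueness of lifts, ρ: Λ → End(B) is a homomorphism of associative algebras.

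For w ∈ C put V_w = ρ(w⊗1+1⊗w). This operator is the lift of Z ↦ wZ+Zw*. If w is symmetric, it is the usual operator V_{w(x,y)}.

Fix n ≥ 1 and put d = 2n. Define an injective linear map ι: F[t₀,…,t_d] → C by

$$\iota(t_0^{k_0}\cdots t_d^{k_d})=X^{k_0}YX^{k_1}Y\cdots X^{k_d}Y.$$

Put

$$\Theta=\prod_{i<j}(t_i-t_j)^2,\qquad e_n=\iota(\Theta)\neq0.$$

**Proposition 1.** *For every s-identity f of degree ≤ n and all x, y, a₁,…,a_k ∈ B, we have V_{e_n} f(a₁,…,a_k) = 0.*

*Proof.* We may assume that B is unital and that f is homogeneous of degree ν ≤ n.

*Step 1.* This step is Zelmanov's absorber argument [Z1], applied with an indeterminate λ. Let K = U_{x−λ}B[λ].

For κ ∈ K, the formula U_{U_a b} = U_aU_bU_a gives U_κB[λ] ⊂ K. In particular κ² = U_κ1 ∈ K, so K is a subalgebra. On the space B[λ]/K we have V_κ² − V_{κ²} = 2U_κ = 0. Hence κ ↦ V_κ is a homomorphism from K to the special algebra End(B[λ]/K)⁽⁺⁾. It therefore kills all values of f on K.

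Consequently the element

$$g=\lambda^{2(n-\nu)}f(U_{x-\lambda}a_1,\dots,U_{x-\lambda}a_k)=\sum_{j=0}^d\lambda^jg_j\qquad(g_j\in B)$$

satisfies

$$g\in K,\qquad V_bg=V_gb\in K\quad\text{for all }b\in B.\tag{3}$$

Since U_{x−λ} = λ² − λV_x + U_x, the top coefficient is g_d = f(a₁,…,a_k).

*Step 2.* Put s = X⊗1 and s′ = 1⊗X, so that V_x = ρ(s+s′) and U_x = ρ(ss′). For c ∈ C⊗C define an F-linear map Φ_c: B[λ] → B by

$$\Phi_c(\lambda^jb)=\rho(\operatorname{tr}(cs^j))\,b.$$

It vanishes on K, because

$$\Phi_c(U_{x-\lambda}\lambda^jb)=\rho\Big(\operatorname{tr}\big(cs^j(s^2-s(s+s')+ss')\big)\Big)b=0.$$

Let u,h ∈ C, with h symmetric. We have

$$\operatorname{tr}(uX^j\otimes1)\,(h\otimes1+1\otimes h)=\operatorname{tr}(uX^jh\otimes1)+\operatorname{tr}(uX^j\otimes h).$$

Together with (3), this gives

$$0=\Phi_{u\otimes1}(V_hg)-\Phi_{u\otimes h}(g)=\sum_{j=0}^dV_{uX^jh}\,g_j.\tag{4}$$

*Step 3.* For 0 ≤ i ≤ d put

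$$\Theta_i=\Theta\Big/\prod_{l\ne i}(t_i-t_l).$$

This is a polynomial, invariant under permutations of t_{i+1},…,t_d. Expand it in monomials in t₀,…,t_i. Each coefficient is invariant under reversing t_{i+1},…,t_d. It therefore corresponds to a symmetric linear combination of the words

$$YX^{k_{i+1}}Y\cdots X^{k_d}Y$$

(the single word Y if i = d). So there are u_α ∈ C and symmetric h_α ∈ C, independent of j, such that

$$\iota(t_i^j\Theta_i)=\sum_\alpha u_\alpha X^jh_\alpha\qquad\text{for all }j.$$

By (4),

$$\sum_{j=0}^d V_{\iota(t_i^j\Theta_i)}\,g_j=0.$$

Sum this over i. By Lagrange interpolation, Σᵢ tᵢʲΘᵢ equals 0 for j < d and Θ for j = d. We obtain V_{e_n}g_d = 0. ∎

## 4. Cyclicity and the proof of Theorem C

An *operator expression* is a formal linear combination W of products L_{c₁}⋯L_{c_k}, where k ≥ 0 and the cᵢ ∈ 𝒥 do not involve x₀. Every Jordan polynomial linear in x₀ has the form Wx₀. Let W† be obtained by reversing every product.

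The next lemma is the instance of the Kashuba–Mathieu symmetry that exchanges the output with the input x₀. We give a direct proof, valid in characteristic ≠ 2.

**Lemma 2.**

1. *If Wx₀ = 0 in 𝒥, then W†x₀ = 0.*
2. *If π(Wx₀) = Σ uᵢx₀vᵢ, then π(W†x₀) = Σ vᵢx₀uᵢ. In particular, if Wx₀ is an s-identity, then so is W†x₀.*

*Proof.* Relations (1) and (2) remain true when all operator products are reversed. For (2), this follows from the linearization of (1):

$$[L_{a\cdot b},L_c]+[L_{b\cdot c},L_a]+[L_{c\cdot a},L_b]=0.$$

Thus the transposed operators on the dual space 𝒥′ satisfy (1) and (2), and 𝒥 ⊕ 𝒥′ is a Jordan algebra. Substitute ψ ∈ 𝒥′ for x₀ in the identity Wx₀ = 0, keeping the other variables fixed. This gives ψ∘W† = 0 for every ψ, which proves (1) of the lemma.

For the second assertion, let l_a and r_a be left and right multiplication in 𝒜. The operator ½(l_a+r_a) is fixed by the anti-automorphism l_ur_v ↦ l_vr_u. This anti-automorphism therefore sends the associative expansion of W to that of W†. ∎

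**Lemma 3.** *Let P be a subspace of a Jordan algebra B that is stable under derivations. The ideal generated by P is P₂ = P + B·P + B·(B·P).*

*Proof.* Let w ∈ P. Both [L_a,L_b]L_cw and L_a[L_b,L_c]w lie in P + B·P. Hence L_aL_bL_cw is symmetric in a,b,c modulo P₂. By (2), 2L_aL_bL_cw ∈ P₂. ∎

**Proof of Theorem C.** Put e = e_{n+2}. Write the Jordan lift of ex₀+x₀e* as Ex₀, where E is a multihomogeneous operator expression in two new variables X, Y.

Let f = Wx₀ be an s-identity of degree ≤ n+2. By Lemma 2, W†x₀ is also such an s-identity. Proposition 1 gives EW†x₀ = 0, and Lemma 2 then gives WE†x₀ = 0. Thus, with p₀ = E†x₀,

$$f(p_0,x_1,\dots,x_k)=0\quad\text{in }\mathcal J.\tag{5}$$

Moreover π(p₀) = x₀e + e*x₀ ≠ 0.

Let p be the full linearization of p₀. It is not an s-identity, because distinct associative words have disjoint sets of linearizations. Its values are linear combinations of values of p₀.

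Let P be the span of the values of p in B. It is stable under derivations, so p(B) = P₂ by Lemma 3. By (5), every s-identity of degree ≤ n+2 that is linear in x₀ vanishes when x₀ is evaluated in P.

Now let f have degree ≤ n. Applying this to f(x₀,…), f(a·x₀,…) and f(a·(b·x₀),…) shows that f vanishes when x₀ is evaluated in P₂. ∎

## 5. Two lemmas on lengths

### Long symmetrized products

The first lemma extends (F2) to longer products. Results of this kind also appear in [MZ].

**Lemma 4.** *For every r there is a multilinear z ∈ 𝒥 with π(z) ≠ 0 such that*

$$\{a_1\cdots a_i\,\pi(z)\,b_1\cdots b_j\}\in SJ$$

*for all 0 ≤ i,j ≤ r and all a₁,…,aᵢ,b₁,…,b_j ∈ SJ.*

*Proof.* Let 𝒜⁽ᵏ⁾ be the span of the products of at most k elements of SJ. It is a multigraded subspace of 𝒜. A product of k elements of SJ is skew-symmetric in its factors modulo 𝒜⁽ᵏ⁻¹⁾.

Reversal of four letters is an even permutation. So for h ∈ ℋ and a,b,c ∈ SJ, (F2) gives habc ≡ {habc} ≡ 0 modulo 𝒜⁽³⁾. Consequently:

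(∗) For k ≥ 3, a product of k+1 elements of SJ with one factor in ℋ lies in 𝒜⁽ᵏ⁾.

By linearization, ℋ contains a nonzero multilinear element h(y₁,…,y_t). Let z₃ be a variable. Define z_{k+1} = h(z_k,y₂,…,y_t), using new variables y₂,…,y_t at each step. Each z_k is a nonzero multilinear element of SJ. Let I_k be the T-ideal of SJ that it generates, so that I_{k+1} ⊂ I_k.

We claim that a product of at most k elements of SJ, one of which is in I_k, lies in 𝒜⁽³⁾. This is clear for k = 3.

For the inductive step it suffices to consider a product of k+1 factors, one of which has the form

$$L_{b_1}\cdots L_{b_j}h(w,c_2,\dots,c_t),\qquad w\in I_k.$$

First regard w, the b's, the c's and the remaining k factors as distinct variables. By (∗), the product is a linear combination of multilinear products of at most k Jordan monomials. In each of these, one factor contains w. After substituting the original elements, that factor lies in I_k. The induction hypothesis now proves the claim.

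Finally, {𝒜⁽³⁾} ⊂ F1 + SJ. So any multilinear lift z of z_k, with k ≥ max(3,2r+1), has the required property. ∎

### A presentation of A by short words

The next lemma is where finite generation is used. It lets us control s-identities of all degrees by those of bounded degree.

Let T be the tensor algebra of the vector space J = J(D), with its product written as juxtaposition. The letters of a word in T are thus arbitrary elements of J. Let T_k be the span of the words of length ≤ k. Let R_k ⊂ T_k be the span of the elements

$$u\,(ab+ba-2\,a\cdot b)\,v,$$

where a,b ∈ J and u,v are words of total length ≤ k−2. Extend π to a homomorphism φ: T → A. It kills every R_k.

**Lemma 5.** *Put ℓ = 2D+1 and r = 2ℓ+3. Then φ(T_ℓ) = A and T_{r−1} ∩ ker φ ⊂ R_r.*

*Proof.* Let G be the quotient of the exterior algebra of J by the ideal generated by the elements

$$(a\cdot b)\wedge c+(b\cdot c)\wedge a+(c\cdot a)\wedge b.$$

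Its component G₂ is the space ℬJ of [KM]. In it,

$$(a\cdot b)\wedge c=a\wedge(b\cdot c)+b\wedge(a\cdot c).$$

By induction on the degree of the first factor, G₂ is spanned by the elements xᵢ∧b. A product of D+1 such elements repeats some xᵢ. Hence G_k = 0 for k > ℓ.

In T, the cyclic sum of the commutators [ab+ba,c] is zero. Therefore

$$[a\cdot b,c]+[b\cdot c,a]+[c\cdot a,b]\in R_3.$$

It follows that a₁∧⋯∧a_k ↦ a₁⋯a_k defines a linear map G_k → T/(T_{k−1}+R_{k+1}). Thus T_k ⊂ T_{k−1}+R_{k+1} for k > ℓ. By induction,

$$T_k\subset T_\ell+R_{k+1}\quad\text{for all }k.\tag{6}$$

This proves φ(T_ℓ) = A.

Now put

$$K=\{w\in T_{\ell+3}: T_\ell\, w\subset R_r\}.$$

We have R_{ℓ+3} ⊂ K. By (6), the spaces T_ℓ, T_{ℓ+1} and T_{ℓ+2} have the same image M in T_{ℓ+3}/K.

Suppose that w ∈ K ∩ T_{ℓ+1} and a ∈ J. For u ∈ T_ℓ, use (6) to write ua = u′+ε with u′ ∈ T_ℓ and ε ∈ R_{ℓ+2}. Then uaw = u′w+εw ∈ R_r. So aw ∈ K.

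We may therefore define operators θ_a on M by θ_a[w] = [aw] for w ∈ T_{ℓ+1}. For w ∈ T_ℓ,

$$(\theta_a\theta_b+\theta_b\theta_a-2\theta_{a\cdot b})[w]=[(ab+ba-2\,a\cdot b)w]=0.$$

Thus θ: J → End(M)⁽⁺⁾ is a Jordan homomorphism.

Make M a left A-module by letting xᵢ act as θ_{xᵢ}. Then π(a) acts as θ_a for all a ∈ J. Hence [w] = φ(w)[1] for w ∈ T_ℓ. If in addition φ(w) = 0, then w ∈ K, and so w = 1w ∈ R_r.

This proves T_ℓ ∩ ker φ ⊂ R_r. Applying (6) with k = r−1 finishes the proof. ∎

## 6. Proof of Theorem A

If D = 1, then S = 0 and we take N = J. Assume D ≥ 2, and choose the following in order:

- ℓ = 2D+1 and r = 2ℓ+3;
- a polynomial z = z(y₁,…,y_m) as in Lemma 4 for this r;
- a polynomial p as in Theorem C for n = 2r+2m.

Let Q = p(J), a T-ideal of J. Theorem C gives the following transfer principle.

> **(TP)** Two multilinear Jordan polynomials in the same variables, of degree ≤ n and with the same image under π, agree on every tuple from J that has an entry in Q.

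### Step 1. Lifting symmetrized products

For 0 ≤ i,j ≤ r, Lemma 4 provides a multilinear Jordan polynomial P_{ij}(a₁,…,aᵢ; y₁,…,y_m; b₁,…,b_j) with

$$\pi(P_{ij})=\{a_1\cdots a_i\,\pi(z)\,b_1\cdots b_j\}.$$

For q ∈ Qᵐ put ζ_q = π(z(q)), a symmetric element of A. Define a bilinear map γ_q: T_r × T_r → J by

$$\gamma_q(a_1\cdots a_i,\ b_1\cdots b_j)=P_{ij}(a_1,\dots,a_i;\,q;\,b_1,\dots,b_j).$$

This map vanishes if either argument lies in R_r. Indeed,

$$P_{ij}(\dots,a,b,\dots)+P_{ij}(\dots,b,a,\dots)-2P_{i-1,j}(\dots,a\cdot b,\dots)$$

is a multilinear s-identity of degree ≤ 2r+m, so (TP) applies. The second argument is treated in the same way.

By Lemma 5, there is therefore a unique bilinear map β_q: A × A → J such that

$$\beta_q(\varphi(u),\varphi(v))=\gamma_q(u,v)\qquad(u,v\in T_{r-1}).$$

For u,v,w ∈ A, a ∈ J and q,q′ ∈ Qᵐ we have

$$\pi\beta_q(u,v)=\{u\zeta_qv\},\tag{7}$$

$$\beta_q(u,v)=\beta_q(v^*,u^*),\tag{8}$$

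$$2\,a\cdot\beta_q(u,v)=\beta_q(\pi(a)u,\,v)+\beta_q(u,\,v\pi(a)),\tag{9}$$

$$\beta_q(u,\,v\zeta_{q'}w)=\beta_{q'}(u\zeta_qv,\,w).\tag{10}$$

To check these, we may assume by Lemma 5 that u,v,w are images of words of length ≤ ℓ. The elements ζ_q and ζ_{q′} are images of the single letters z(q) and z(q′). So every argument is represented by a word of length at most 2ℓ+1 ≤ r−1.

Equation (7) now holds by definition. In each of (8)–(10), regard the letters of u,v,w, the element a, and the entries of q,q′ as distinct variables. The two sides become multilinear Jordan polynomials of degree ≤ 3ℓ+2m ≤ n. They have the same image under π:

- for (8), because {c*} = {c};
- for (9), because a{c}+{c}a = {ac}+{ca} when a is symmetric;
- for (10), because both sides map to the symmetrization of the same product.

So (TP) proves all three.

### Step 2. Removing the dependence on q

Let 𝔞 be the ideal of A generated by all ζ_q. It is stable under *.

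Let 𝒫 be the free A-bimodule on symbols [q], q ∈ Qᵐ. Define a surjective bimodule map μ: 𝒫 → 𝔞 and a linear map β: 𝒫 → J by

$$\mu(u[q]v)=u\zeta_qv,\qquad\beta(u[q]v)=\beta_q(u,v).$$

Equation (10) says that

$$\beta(\xi\,\mu(\eta))=\beta(\mu(\xi)\,\eta)\qquad(\xi,\eta\in\mathcal P).$$

This bilinear function of (ξ,η) vanishes when μ(η) = 0, by its left side, and when μ(ξ) = 0, by its right side. It also takes the same value at (ξc,η) and (ξ,cη) for c ∈ A. So it defines a linear map 𝔞⊗_A𝔞 → J.

By (F3), 𝔞 is a flat right A-module. Hence multiplication 𝔞⊗_A𝔞 → 𝔞² is an isomorphism. We obtain a well-defined linear map

$$\sigma:\mathfrak a^2\to J,\qquad\sigma(u\zeta_qv\zeta_{q'}w)=\beta_q(u,\,v\zeta_{q'}w).$$

For c ∈ 𝔞² and a ∈ J,

$$\pi\sigma(c)=\{c\},\qquad 2\,a\cdot\sigma(c)=\sigma(\pi(a)c+c\pi(a)),\qquad\sigma(c^*)=\sigma(c).\tag{11}$$

The first two equations follow from (7) and (9). For the third, take c = uζ_q vζ_{q′}w. By (8) and (10),

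$$\sigma(c^*)=\beta_{q'}(w^*,\,v^*\zeta_qu^*)=\beta_{q'}(u\zeta_qv,\,w)=\sigma(c).$$

### Step 3. The ideal N

Put N = σ(𝔞²).

*N is a T-ideal.* It is an ideal by (11). It is spanned by the elements γ_q(u, v z(q′) w), where u,v,w are words of length ≤ ℓ and q,q′ ∈ Qᵐ. Every endomorphism of J preserves Q, and so sends such an element to another of the same form.

*N ∩ S = 0.* If πσ(c) = 0, then {c} = 0. By (11), σ(c) = σ({c}) = 0.

*N ≠ 0.* Substitute copies of p in disjoint sets of variables for the variables of z. The resulting multilinear polynomial has nonzero image in 𝒜, since π(z) and π(p) are nonzero.

The elements x₁x₂ⁱx₁ (i ≥ 1) lie in π(J) and freely generate a free associative subalgebra of A. Evaluating the polynomial at their Jordan lifts gives q ∈ Qᵐ with ζ_q ≠ 0. Then πσ(ζ_q²) = ζ_q² ≠ 0.

Finally, any nonzero element of N is an identity of J/N and is not an s-identity. Thus J/N is PI. ∎

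## 7. Finite bases and growth

We use the theorem of Vaĭs and Zelmanov in the following form, which is also recalled in the introductions of [CK, DS].

**Theorem** [VZ]. *Let B be a finitely generated Jordan PI-algebra over a field of characteristic 0. Then every T-ideal of 𝒥 containing the identities of B is finitely generated as a T-ideal.*

**Proof of Theorem B.** For a T-ideal I of J, let Id(J/I) ⊂ 𝒥 be the T-ideal of identities of J/I. The map I ↦ Id(J/I) preserves inclusions, and Id(J/I) ∩ J = I.

If I ⊄ S, then J/I is a finitely generated PI-algebra. By [VZ], the T-ideals of J containing I then satisfy the ascending chain condition.

Let I₁ ⊂ I₂ ⊂ ⋯ be any chain of T-ideals of J. If some I_k is not contained in S, the chain stabilizes by the preceding paragraph.

Otherwise, take N from Theorem A. The chain I_k+N stabilizes, since N ⊄ S. As I_k ⊂ S and N ∩ S = 0, we have

$$I_k=(I_k+N)\cap S.$$

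So the original chain stabilizes too.

It follows that the T-ideal generated by any subset of J is generated by a finite part of that subset. ∎

For the last application we use Medvedev's theorem [M2]: *the universal multiplicative envelope of a finitely generated Jordan PI-algebra is an associative PI-algebra.* A subscript n below denotes the homogeneous component of degree n.

**Corollary 6.** *Let char F ≠ 2. For every D there is a constant c = c(D) such that*

$$\dim S_n(D)=O(n^c),\qquad \dim J_n(D)=\tfrac12\big(D^n+D^{\lceil n/2\rceil}\big)+O(n^c).$$

*Proof.* We may assume D ≥ 2. By (2), J_n is spanned by products of at most n of the operators L_{xᵢ} and L_{xᵢ·x_j}, applied to the generators.

On J/N these finitely many operators generate a PI-algebra, by [M2]. That algebra has polynomial growth by Shirshov's height theorem [ZSSS]. Hence J/N has polynomial growth. Since S embeds in J/N, the first estimate follows.

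By Lemma 5, A_n is spanned by products of at most ℓ homogeneous elements of π(J), of total degree n. Since π(N) ⊂ 𝔞², the image of A_n in A/𝔞² has polynomially bounded dimension.

By (11), every symmetric element of 𝔞² lies in π(J). So π(J_n) has polynomially bounded codimension in the symmetric part of A_n. That part has dimension (Dⁿ+D^{⌈n/2⌉})/2. The second estimate follows from dim J_n = dim S_n + dim π(J_n). ∎

## References

[C1] P. M. Cohn, On homomorphic images of special Jordan algebras, *Canad. J. Math.* 6 (1954), 253–264.

[C2] P. M. Cohn, On a generalization of the Euclidean algorithm, *Proc. Cambridge Philos. Soc.* 57 (1961), 18–30.

[CK] D. Martinez Correa, P. Koshlukov, Specht property of varieties of graded Lie algebras, arXiv:2208.08550.

[DH] V. Dotsenko, I. R. Hentzel, On the conjecture of Kashuba and Mathieu about free Jordan algebras, arXiv:2507.00437.

[DS] D. Diniz, M. da Silva Souza, Specht property for the 2-graded identities of B_m, arXiv:1601.03351.

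[G] C. M. Glennie, Some identities valid in special Jordan algebras but not valid in all Jordan algebras, *Pacific J. Math.* 16 (1966), 47–59.

[J] N. Jacobson, *Structure and Representations of Jordan Algebras*, AMS Colloq. Publ. 39, 1968.

[KM] I. Kashuba, O. Mathieu, On the free Jordan algebras, arXiv:1910.06841.

[Mac] I. G. Macdonald, Jordan algebras with three generators, *Proc. London Math. Soc.* 10 (1960), 395–408.

[M1] Yu. A. Medvedev, Nil elements of a free Jordan algebra, *Siberian Math. J.* 26 (1985), 271–277.

[M2] Yu. A. Medvedev, Representations of finitely generated Jordan PI-algebras, *Math. USSR-Izv.* 32 (1989), 63–76.

[MZ] K. McCrimmon, E. Zelmanov, The structure of strongly prime quadratic Jordan algebras, *Adv. Math.* 69 (1988), 133–222.

[Sv] S. R. Sverchkov, Jordan s-identities in three variables, *Algebra and Logic* 50 (2011), 62–88.

[SZ] I. Shestakov, E. Zelmanov, Simple unital Jordan superalgebras, arXiv:2606.08354.

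[VZ] A. Ya. Vaĭs, E. I. Zelmanov, Kemer's theorem for finitely generated Jordan algebras, *Soviet Math. (Iz. VUZ)* 33:6 (1989), 38–47.

[Z1] E. I. Zelmanov, On prime Jordan algebras, *Algebra i Logika* 18 (1979).

[Z2] E. I. Zelmanov, On prime Jordan algebras II, *Siberian Math. J.* 24 (1983).

[ZSSS] K. A. Zhevlakov, A. M. Slin'ko, I. P. Shestakov, A. I. Shirshov, *Rings That Are Nearly Associative*, Academic Press, 1982.
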